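\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hm}{\mathcal H}
\newcommand{\CH}{C^1_{\rm H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Intrinsic rectifiability via Lipschitz images]{A characterization of intrinsic rectifiability in Carnot groups by Lipschitz images}
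\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a Carnot group of topological dimension $n$ and Hausdorff dimension $Q$. We prove that the codimension-one rectifiability of Franchi, Serapioni and Serra Cassano is equivalent to a definition by Lipschitz images, in the manner of Federer and Pauls. The parametrizing spaces are the metric spaces of finite $\Hm^{Q-1}$-measure and positive lower density whose tangents are almost everywhere homeomorphic to $\R^{n-1}$. It follows that intrinsic rectifiability is preserved by Lipschitz maps, and that it can be recognized from the distance on the set alone. We also prove that every Lipschitz map from one of these spaces to $\G$ splits into countably many bi-Lipschitz pieces and a part with null image. As an application we answer a question of Antonelli and Le Donne on Lipschitz maps from a snowflake of $\R^3$ to the Heisenberg group. The proofs do not differentiate the maps, which may be nowhere differentiable.
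\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{State of the art:} A Euclidean rectifiable set of codimension one can be defined by coverings with $C^1$-hypersurfaces, or by coverings with Lipschitz images of subsets of $\R^{n-1}$. The equivalence of the two definitions is what makes rectifiability a metric property, stable under Lipschitz maps.

In a Carnot group, Euclidean domains are no longer suitable \cite{AK}, and the two definitions have developed separately. Franchi, Serapioni and Serra Cassano \cite{FSSC01,FSSC03} use coverings with $\CH$-hypersurfaces. Their notion, which we call \emph{$\CH$-rectifiability}, describes the boundaries of sets of finite perimeter. They proved this in step 2, and Verzellesi \cite{Ver} has recently proved it in every step. Pauls \cite{Pau} and Cole and Pauls \cite{CP} use Lipschitz images of subsets of Carnot groups, or of their homogeneous subgroups. In Heisenberg groups, hypersurfaces with H\"older horizontal normal have such parametrizations \cite{DFO}.

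Antonelli and Le Donne \cite{AL} showed that the two approaches disagree in general. They found a smooth hypersurface that has no Lipschitz parametrization by countably many Carnot groups of its dimension. It also has no bi-Lipschitz parametrization by countably many doubling spaces each having a single bi-Lipschitz type of tangent. This leaves the problem of finding a class of parametrizing spaces that does give $\CH$-rectifiability.

Any solution has to show that Lipschitz images are $\CH$-rectifiable, and the difficulty is the lack of a Rademacher theorem. There is one on Carnot groups \cite{Pan}, and one on hypersurfaces of $\mathbb H^m$ for $m\ge2$ \cite{JNGV23}. But a tangent group need not be generated by its horizontal directions. In $\mathbb H^1$ it is $\R\times(\R,|\cdot|^{1/2})$, which carries nowhere differentiable Lipschitz functions. Bi-Lipschitz images in $\mathbb H^1$ of this \emph{entire} plane are rectifiable, even quantitatively \cite{FOR,Orp}. Such images are closed surfaces, whereas the image of a measurable subset may be totally disconnected. We know of no earlier proof that $\CH$-rectifiability is invariant under bi-Lipschitz maps between subsets, even in $\mathbb H^1$.

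Two criteria in terms of tangents are also close to our subject. Merlo \cite{Mer} proved that, under density bounds, a codimension-one measure in a Carnot group is rectifiable if its tangents are vertical hyperplanes. Bate \cite{Bat} proved that a metric space of finite $\Hm^k$-measure and positive lower density is $k$-rectifiable if its tangents are bi-Lipschitz to $\R^k$, with constants depending on the point.

\medskip
\textbf{Results:} We call a metric space an \emph{$(s,k)$-space} if it has finite $\Hm^s$-measure and if, almost everywhere, its lower $s$-density is positive and all its approximate tangents are homeomorphic to $\R^k$ (Definition \ref{def:space}). Nothing is assumed about the distances on the tangents, which may change with the point and with the scale. Throughout, $\G$ is a Carnot group of topological dimension $n\ge3$ and Hausdorff dimension $Q$.

\begin{theorem}\label{thm:A}
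For a set $E\subseteq\G$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $E$ is $\CH$-rectifiable.
\item Up to an $\Hm^{Q-1}$-null set, $E$ is covered by countably many Lipschitz images of $(Q-1,n-1)$-spaces.
\end{enumerate}
If $E$ is Borel and $\Hm^{Q-1}(E)<\infty$, they are also equivalent to
\begin{enumerate}[\rm(i)]\setcounter{enumi}{2}
\item $E$, with the restricted distance, is a $(Q-1,n-1)$-space.
\end{enumerate}
In particular, Lipschitz images in $\G$ of $\CH$-rectifiable subsets of $\G$ are $\CH$-rectifiable.
\end{theorem}

Thus the group law enters the definition of rectifiability only through the distance and the two numbers $n$ and $Q$. Our second theorem describes the parametrizing maps.

\begin{theorem}\label{thm:B}
Let $X$ be a $(Q-1,n-1)$-space and let $f:X\to\G$ be Lipschitz. Then $X=N\cup\bigcup_{i\in\mathbb N}K_i$, where $\Hm^{Q-1}(f(N))=0$, the sets $K_i$ are compact, and each $f|_{K_i}$ is a bi-Lipschitz embedding into a $\CH$-hypersurface.
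\end{theorem}

For homogeneous groups with the two dimensions of a hypersurface, it follows that rectifiability in the sense of Cole and Pauls implies $\CH$-rectifiability, and that its Lipschitz and bi-Lipschitz versions agree (Corollary \ref{cor:Pauls}). It also follows that every Lipschitz map from a subset of $(\R^3,|\cdot|^{3/4})$ to $\mathbb H^1$ has $\Hm^4$-null image, which answers a question in \cite[Section 3]{AL} (Corollary \ref{cor:Holder}).

The theorems are limited to codimension one. For general Carnot groups this is necessary, since invariance under bi-Lipschitz maps fails in codimension two. The topological dimension of the parametrizing spaces cannot be lowered, and no countable subclass of them suffices in general. See Section \ref{sub:sharp}.

\medskip
\textbf{Comments and ideas of the proofs:} We prove directly that a Lipschitz image of a $(Q-1,n-1)$-space is almost covered by essential boundaries of sets of finite perimeter (Theorem \ref{thm:boundaries}). The rectifiability of such boundaries is then quoted. In step 2 we need only \cite{FSSC03}, while in arbitrary step we rely on the preprint \cite{Ver}.

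Suppose that a compact piece $f(K)$ of positive measure meets every essential boundary in a null set. After shrinking $K$, the blow-ups of $f$ are finite-to-one, as in David and Semmes \cite{DS}. By dimension theory, a blow-up $F$ crosses some segment with non-zero intersection number. We then approximate $F$ by continuous surfaces that lie in the rescaled copies of $f(K)$, except for a part whose measure tends to zero. The isoperimetric inequality shows that a small perturbation of the segment avoids these surfaces. This is a contradiction.

The approximating surfaces are built by an iteration with a stopping time, an idea that we take from the H\"older surfaces of \cite{Bat}. Here the topological and Hausdorff dimensions differ, and the tangents have no Lipschitz extension property. We therefore give up all control on the modulus of continuity and on the multiplicity of the surfaces, and estimate only the measure of their images.

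The closest predecessor of Theorem \ref{thm:B} is the theorem of G.~C.~David \cite{Dav}, for maps defined on whole cubes of Ahlfors regular, linearly locally contractible manifolds, with values in manifolds of the same dimensions. Like that work, which uses \cite{BK}, we apply degree theory to blow-ups of bounded multiplicity. The surfaces just described let us do so when the domain is only measurable.

\medskip
\textbf{Structure of the paper:} Section \ref{sec:prel} contains background and a topological lemma. In Section \ref{sec:notions} we define $(s,k)$-spaces and select the pieces on which we work. In Section \ref{sec:construction} we construct the surfaces. Theorem \ref{thm:A} is proved in Section \ref{sec:main}. Theorem \ref{thm:B} and its consequences are proved in Section \ref{sec:pieces}.

\section{Preliminaries}\label{sec:prel}

\subsection{Some standard definitions}
We identify $\G$ with $\R^n$ through exponential coordinates. We write $d$ for a Carnot--Carath\'eodory distance, $\delta_r$ for the dilations, and $|A|$ for the Lebesgue measure of $A$. On bounded sets the Euclidean distance satisfies $|p-q|\le Cd(p,q)$.

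Our metric spaces are Borel subsets of complete separable ones, and we embed them isometrically in $\ell^\infty$ when convenient. Suppose that $\Hm^s(X)<\infty$, where $s>0$. Then $\mu:=\Hm^s|_X$ is inner regular. For every Borel set $A\subseteq X$ and almost every $x\in A$ we have, by \cite[2.10.19]{Fed},
\begin{equation}\label{eq:density}
\mu(B(x,r))=O(r^s),\qquad \mu(B(x,r)\setminus A)=o(r^s)\qquad\text{as }r\to0.
\end{equation}
A point of $A$ with the second property is a \emph{density point} of $A$.

We use the pointed Gromov--Hausdorff distance on pointed proper metric spaces. Its topology is separable. Two spaces at distance less than $\eps$ come with \emph{comparison maps} in both directions. These maps need not be continuous. On balls of radius comparable to $1/\eps$ they preserve base points and distances, and invert each other, up to errors $O(\eps)$.

If $K$ is compact and doubling, $\Tan(K,x)$ is the set of limits of $(r^{-1}K,x)$ along sequences $r\to0$. It is compact and closed under rescaling, and the distance from $(r^{-1}K,x)$ to it tends to zero.

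\subsection{Hypersurfaces and sets of finite perimeter}
A \emph{$\CH$-hypersurface} is locally the zero set of a continuous function whose horizontal gradient is continuous and nowhere zero. A set is \emph{$\CH$-rectifiable} if countably many $\CH$-hypersurfaces cover it up to an $\Hm^{Q-1}$-null set. We use the following known facts.
\begin{enumerate}[(H1)]
\item A $\CH$-hypersurface $S$ is locally Ahlfors $(Q-1)$-regular. For $p\in S$ the sets $\delta_{1/r}(p^{-1}S)$ converge locally in the Hausdorff distance, as $r\to0$, to a vertical hyperplane $T^{\rm I}_pS$. See \cite[Section 2]{AL}.
\item Let $T$ be a vertical hyperplane and $V\notin T$ a horizontal vector. Each point is uniquely of the form $p=\pi(p)\exp(tV)$ with $\pi(p)\in T$. The map $\pi$ is continuous, and $\mathcal L^{n-1}(\pi(B(p,r)))=cr^{Q-1}$ for all $p$ and $r$ \cite{FS}. Hence $\mathcal L^{n-1}(\pi(A))\le C\Hm^{Q-1}(A)$ for every $A\subseteq\G$.
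\end{enumerate}

We denote by $\Per(\Omega,\cdot)$ the horizontal perimeter measure of $\Omega$. The \emph{essential boundary} $\partial^*\Omega$ is the set of points at which $\Omega$ has neither density $0$ nor density $1$.
\begin{enumerate}[(P1)]
\item A bounded open set $\Omega$ with $\Hm^{Q-1}(\partial\Omega)<\infty$ has finite perimeter. To see this, add to $\Omega$ an efficient finite cover of $\partial\Omega$ by small balls, and use lower semicontinuity.
\item If $\Omega$ has finite perimeter, then $\Per(\Omega,\cdot)$ is comparable to $\Hm^{Q-1}|_{\partial^*\Omega}$, with constants depending only on $\G$ \cite{Amb,AMP}.
\item For every open metric ball $B$ we have, by \cite{GN},
$$\min\{|B\cap\Omega|,|B\setminus\Omega|\}^{(Q-1)/Q}\le C\Per(\Omega,B).$$
\end{enumerate}

\begin{theorem}[\cite{FSSC03} in step 2, {\cite[Theorem 1.1]{Ver}} in general]\label{thm:DG}
If $\Omega\subseteq\G$ has finite perimeter, then $\partial^*\Omega$ is $\CH$-rectifiable.
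\end{theorem}

The references state this for the reduced boundary. That set carries the perimeter measure, so by (P2) it contains almost all of $\partial^*\Omega$.

\subsection{Straight simplices}
Let $\Delta^i$ be the standard simplex, with vertices $e_0,\dots,e_i$. Given $q_0,\dots,q_i\in\G$, we define $\langle q_0,\dots,q_i\rangle:\Delta^i\to\G$ by induction. We set $\langle q_0\rangle:=q_0$ and, for $b$ in the face opposite to $e_0$,
$$
\langle q_0,\dots,q_i\rangle\big((1-t)e_0+tb\big):=q_0\exp\Big(t\log\big(q_0^{-1}\langle q_1,\dots,q_i\rangle(b)\big)\Big).
$$
These maps are continuous. The construction commutes with passing to faces, with left translations and with dilations.

\begin{lemma}\label{lem:simplex}
If $i\le n-1$ and $d(q_0,q_l)\le t$ for all $l$, then the image of $\langle q_0,\dots,q_i\rangle$ has diameter at most $Ct$ and $\Hm^{Q-1}$-measure at most $Ct^{Q-1}$. Moreover, Euclidean spheres have finite $\Hm^{Q-1}$-measure.
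\end{lemma}
\begin{proof}
We may assume $q_0=0$ and $t=1$. The image is then parametrized by a polynomial map on $[0,1]^i$ of bounded degree and with bounded coefficients. So it is bounded, and for $\rho<1$ it is covered by $C\rho^{1-n}$ Euclidean balls of radius $\rho$.

Take a maximal $\rho$-separated subset, for $d$, of one of these balls. The metric balls of radius $\rho/3$ around its points are disjoint, have volume $c\rho^Q$, and lie in a Euclidean ball of radius $C\rho$. So the subset has at most $C\rho^{n-Q}$ points. Altogether, $C\rho^{1-Q}$ metric balls of radius $\rho$ cover the image. The same count applies to spheres.
\end{proof}

\subsection{Intersection numbers}
A \emph{domain} is a compact piecewise linear $(n-1)$-submanifold of $\R^{n-1}$ with boundary. Let $D$ be a domain, and let $h:D\to\R^n$ and $\gamma:[0,1]\to\R^n$ be continuous. Suppose that $h(\partial D)$ misses the image of $\gamma$ and that $h(D)$ misses its endpoints. The \emph{intersection number} $I(h,\gamma)$ is the degree at $0$ of the map $(a,t)\mapsto h(a)-\gamma(t)$ on $D\times[0,1]$. If $I(h,\gamma)\ne0$, then any two continuous maps that are uniformly close enough to $h$ and $\gamma$ have intersecting images.

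If $h$ takes values in a hyperplane and $\gamma$ is a segment crossing it at $w$, then $I(h,\gamma)=\pm\deg(h,D,w)$. If the segment does not cross the hyperplane, it can be pushed off it, and $I(h,\gamma)=0$.

The next lemma follows the classical argument of Alexandroff on essential maps.

\begin{lemma}\label{lem:top}
Let $F:\R^k\to\R^n$ be continuous and proper, with finite fibers and with $|F(\R^k)|=0$. Then $k\le n-1$. If $k=n-1$, every non-empty open set $O\subseteq\R^k$ contains a domain $D$ such that $I(F|_D,\gamma)\ne0$ for some segment $\gamma$.
\end{lemma}
\begin{proof}
Fix closed cubes $J\subseteq\operatorname{int}J'$ with $J'\subseteq O$. The fibers of $F$ contain no non-trivial continuum. By compactness, connected subsets of $J'$ on which $F$ has small oscillation therefore have uniformly small diameter.

It follows that $F|_J$ is not a uniform limit of continuous maps into polyhedra of dimension less than $k$. Indeed, such a polyhedron has arbitrarily fine open covers in which each point lies in at most $k$ sets. The components of the preimages would give arbitrarily fine open covers of $J$ with the same property, against Lebesgue's covering theorem.

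Take a cubical grid of side $\eps$ in $\R^n$ such that the centers of the cubes avoid $F(\R^k)$. Let $\rho$ be the radial retraction from these centers onto the $(n-1)$-skeleton, and put $G:=\rho\circ F$. Then $|G-F|\le\sqrt n\,\eps$. This proves $k\le n-1$.

Let $k=n-1$. Given a $k$-face $\sigma$ of the grid, let $c_\sigma$ be its center, and let $\gamma_\sigma$ join the centers of the two adjacent cubes. Choose a domain that is a neighbourhood of the compact set $G^{-1}(c_\sigma)$ and lies in the open set $G^{-1}(\operatorname{int}\sigma)$. For each component $D$ of this domain,
$$I(F|_D,\gamma_\sigma)=\pm\deg(G,D,c_\sigma),$$
because the linear homotopy $F_t$ from $F$ to $G$ avoids the centers of the cubes and satisfies $\rho\circ F_t=G$. The oscillation of $F$ on $D$ is $O(\eps)$. So, for small $\eps$, every component $D$ that meets $J$ lies in $J'$.

Suppose that all these components have degree zero. By Hopf's extension theorem we can redefine $G$ inside each of them, keeping the boundary values, so that it takes values in $\operatorname{int}\sigma\setminus\{c_\sigma\}$. Retracting radially from the points $c_\sigma$, we obtain a map from $J$ to the $(k-1)$-skeleton within $O(\eps)$ of $F$. For small $\eps$ this is impossible.
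\end{proof}

\section{Notions of rectifiability}\label{sec:notions}

\subsection{The parametrizing spaces}
Let $\Hm^s(X)<\infty$ and $\mu=\Hm^s|_X$. We call a compact set $K\subseteq X$ \emph{uniform} if, for some $C$,
$$
C^{-1}r^s\le\mu(B(x,r))\le Cr^s\qquad\text{for all }x\in K\text{ and }0<r\le1.
$$
In a uniform set, a ball of radius $R$ is covered by $C'(R/r)^s$ balls of radius $r<R$. The same then holds in its tangents. Countably many uniform sets cover almost all of $X$ exactly when $\liminf_{r\to0}r^{-s}\mu(B(x,r))>0$ almost everywhere.

If $K\subseteq K_0$ are uniform and $x$ is a density point of $K$, the lower bound on balls gives
\begin{equation}\label{eq:porous}
\dist(z,K)=o(d(z,x))\qquad\text{as }z\to x,\ z\in K_0.
\end{equation}
Hence $\Tan(K,x)=\Tan(K_0,x)$. A union of two uniform sets is uniform. So these tangents are, almost everywhere, independent of the uniform set, and we call them the \emph{approximate tangents} of $X$.

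\begin{definition}[$(s,k)$-space]\label{def:space}
A metric space $X$ with $\Hm^s(X)<\infty$ is an \emph{$(s,k)$-space} if, at $\Hm^s$-almost every point, its lower $s$-density is positive and all its approximate tangents are homeomorphic to $\R^k$.
\end{definition}

\begin{remark}\label{rem:examples}
This class is invariant under bi-Lipschitz homeomorphisms. By \eqref{eq:density}, it contains the Borel subsets of its members, and every space of finite measure that is almost covered by countably many of its members.

Compact subsets of a homogeneous group of Hausdorff dimension $s$ and topological dimension $k$ are $(s,k)$-spaces. By (H1), compact subsets of $\CH$-hypersurfaces of $\G$ are $(Q-1,n-1)$-spaces.
\end{remark}

\subsection{Quantitative connectivity of the tangents}
We now show that the topological assumption in Definition \ref{def:space} is automatically quantitative. A space $Y$ is \emph{$(\Lambda,N)$-connected}, with $\Lambda\ge1$, if for $0\le i<N$ every continuous map $g:S^i\to Y$ has a continuous extension to the ball $D^{i+1}$ whose image has diameter at most $\Lambda\diam g(S^i)$. Normed spaces are $(1,N)$-connected for all $N$.

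The following extension over skeleta is standard, see for instance \cite{Sem}.

\begin{lemma}\label{lem:transfer}
Let $Y$ be $(\Lambda,N)$-connected and let $P$ be a compact polyhedron of dimension at most $N$. Let $u:P\to Y$ be any map such that each point has a neighbourhood $U$ with $\diam u(U)\le\eta$. Then there is a continuous $g:P\to Y$ with $d(g,u)\le C(\Lambda,N)\eta$. If $u$ is continuous on a subpolyhedron $P_0$, we can take $g=u$ on $P_0$.
\end{lemma}
\begin{proof}
Triangulate $(P,P_0)$ so that $\diam u(\sigma)\le\eta$ for each simplex $\sigma$. Put $g=u$ on $P_0$ and on the vertices. Extend over the other simplices in order of dimension. By induction, $\diam g(\sigma)\le(2\Lambda)^{\dim\sigma}\eta$.
\end{proof}

We use this lemma to \emph{transfer} a continuous map between two close spaces: we compose it with a comparison map, and then replace the result by a continuous map.

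\begin{lemma}\label{lem:LLC}
Let $\mathcal T$ be a compact family of pointed proper metric spaces, all homeomorphic to $\R^k$. Suppose that $\mathcal T$ is closed under rescaling and under change of base point. Then for every $N$ there is $\Lambda$ such that all the members of $\mathcal T$ are $(\Lambda,N)$-connected.
\end{lemma}
\begin{proof}
The case $N=0$ is vacuous. Assume the statement for $N$. We claim that there is $R$ with the following property. If $Y\in\mathcal T$ and $g:S^N\to Y$ has image of diameter $\delta$, then $g$ extends to the $N$-skeleton of some triangulation of $D^{N+1}$ so that
\begin{itemize}
\item the whole image has diameter at most $R\delta$;
\item the boundary of each $(N+1)$-simplex has image of diameter at most $\delta/2$.
\end{itemize}

Otherwise there are counterexamples $g_m:S^N\to Y_m$ for $R=m$. We may assume that $\delta=1$, that the base point $y_m$ is in the image of $g_m$, and that $(Y_m,y_m)\to(Y,y)\in\mathcal T$. Transfer $g_m$ to a map into $B(y,2)\subseteq Y$, with error $o(1)$. The ball $B(y,2)$ is contractible inside some $B(y,R_0)$. So the transferred map extends to $G_m:D^{N+1}\to B(y,R_0)$. Triangulate $D^{N+1}$ so that $G_m$ oscillates by at most $1/4$ on each simplex. Transfer its restriction to the $N$-skeleton back to $Y_m$, prescribing the values $g_m$ on $S^N$. The error is again $o(1)$, which is a contradiction for large $m$.

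Now apply the claim to $g$, then to the boundary of each resulting simplex, and so on. On a simplex of the $j$-th generation, all the values defined in this process form a set of diameter at most $4R2^{-j}\delta$. A point that never receives a value lies in the interiors of a nested sequence of simplices, and we send it to the limit of the images of their boundaries. The resulting extension is continuous and has diameter at most $4R\delta$.
\end{proof}

\begin{lemma}\label{lem:tangents}
Let $K_0$ be a uniform subset of an $(s,k)$-space. For almost every $x\in K_0$ there is $\Lambda$ such that all the members of $\Tan(K_0,x)$ are $(\Lambda,k)$-connected.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:LLC} it suffices to show that $\Tan(K_0,x)$ is closed under change of base point. This is a principle of Preiss \cite{Pre}, see \cite{LD} for metric spaces, and we recall its proof.

For $\mathcal U$ in a countable base of the Gromov--Hausdorff topology and $j\in\mathbb N$, consider the compact set
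$$A_{\mathcal U,j}:=\{z\in K_0:(r^{-1}K_0,z)\notin\mathcal U\text{ for all }r<1/j\}.$$
Almost every $x$ is a density point of each of these sets that contains it. Fix such an $x$, and let $(r_m^{-1}K_0,x)\to(Y,y)$ and $y'\in Y$. If $(Y,y')\notin\Tan(K_0,x)$, then $x\in A_{\mathcal U,j}$ for some $j$ and some $\mathcal U\ni(Y,y')$. By \eqref{eq:porous} there are $z_m\in A_{\mathcal U,j}$ with $(r_m^{-1}K_0,z_m)\to(Y,y')$. This contradicts the definition of $A_{\mathcal U,j}$.
\end{proof}

\subsection{Good sets and blow-ups}
Let $X$ be an $(s,k)$-space and let $f:X\to\G$ be Lipschitz.

\begin{definition}[Good set]\label{def:good}
A compact set $K\subseteq X$ is \emph{good} if the following hold.
\begin{enumerate}[(G1)]
\item There are a uniform set $K_0\supseteq K$ and a number $\Lambda$ such that the distance from $(r^{-1}K_0,x)$ to the class of $(\Lambda,k)$-connected spaces tends to $0$ as $r\to0$, uniformly in $x\in K$.
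\item The map $f$ is injective on $K$, and there is $C$ such that $\mu(K\cap f^{-1}(B(p,r)))\le Cr^s$ for all $p\in\G$ and $r>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
Every Borel set $A\subseteq X$ with $\Hm^s(f(A))>0$ contains a good set of positive measure.
\end{lemma}
\begin{proof}
By inner regularity we may assume that $A$ is compact. By the Federer--Morse theorem \cite{FM}, some Borel set $A'\subseteq A$ is mapped bijectively onto $f(A)$. The measure $Z\mapsto\Hm^s(f(Z\cap A'))$ is non-zero and bounded by a multiple of $\mu$. Its density is at least some $c>0$ on a Borel set $A''\subseteq A'$ of positive measure.

Apply the first estimate in \eqref{eq:density} to $f(A)$. On a subset of $A''$ of positive measure we get $\Hm^s(f(A)\cap B(f(x),r))\le Cr^s$ for all $r>0$, with one constant $C$. This subset satisfies (G2). Choose in it a uniform set $K_0$ of positive measure.

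The distance appearing in (G1) is a continuous function of $(x,r)$. By Lemma \ref{lem:tangents}, for some integer $\Lambda$ it tends to zero on a subset of $K_0$ of positive measure. Egorov's theorem gives $K$.
\end{proof}

Let $K$ be good. We call $x\in K$ \emph{typical} if it is a density point of $K$ and all the members of $\Tan(K,x)$ are homeomorphic to $\R^k$. Almost every point of $K$ is typical. Given such a point and a sequence $r_m\to0$, set
$$f_m:=\delta_{1/r_m}\big(f(x)^{-1}f\big).$$
Along a subsequence, $(r_m^{-1}K,x)$ converges to some $(Y,y)$, with comparison maps $\phi_m:Y\to K$. By the Arzel\`a--Ascoli argument we may also assume that $f_m\circ\phi_m$ converges uniformly on bounded sets to a Lipschitz map $F:Y\to\G$. We call $F$ a \emph{blow-up} of $f$ at $x$. We identify $Y$ with $\R^k$ by a homeomorphism.

\begin{lemma}\label{lem:blowup}
A blow-up $F$ at a typical point is proper and has finite fibers. If $s<Q$, then $|F(Y)|=0$.
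\end{lemma}
\begin{proof}
Let $a_1,\dots,a_N\in Y$ be $\rho$-separated, with images in one ball of radius $\rho$. For large $m$ the sets $K\cap B(\phi_m(a_i),\rho r_m/3)$ are disjoint. Each has measure at least $c(\rho r_m)^s$, because $K$ is uniform and $x$ is a density point. Their images under $f$ lie in one ball of radius $C\rho r_m$. By (G2), $N$ is bounded independently of $\rho$.

Hence fibers are finite and preimages of balls are bounded. Finally, $\Hm^s$ is finite on the balls of $Y$, so $\Hm^Q(F(Y))=0$ if $s<Q$.
\end{proof}

\section{Surfaces that are almost contained in a Lipschitz image}\label{sec:construction}

In this section $s=Q-1$ and $k=n-1$. We fix an $(s,k)$-space $X\subseteq\ell^\infty$, a Lipschitz map $f:X\to\G$, and a good set $K\subseteq K_0$. The letter $P$ denotes a compact polyhedron of dimension at most $k$. No constant will depend on $P$. Our aim is the following result.

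\begin{proposition}\label{prop:filling}
Let $F:Y\to\G$ be a blow-up at a typical point $x\in K$, with $r_m$, $f_m$ and $\phi_m$ as above. Let $D\subseteq Y$ be a domain. Then, for large $m$, there are continuous maps $h_m:D\to\G$ and compact sets $K_m\subseteq K$ such that
\begin{enumerate}[\rm(a)]
\item $h_m\to F$ uniformly on $D$;
\item $K_m$ lies within distance $o(r_m)$ of $\phi_m(D)$;
\item $\Hm^s\big(h_m(D)\setminus f_m(K_m)\big)\to0$.
\end{enumerate}
\end{proposition}

We first move a surface closer to $K_0$. This is possible wherever the surface is near $K$.

\begin{lemma}\label{lem:halve}
There is $R=R(\Lambda,k)\ge1$ with the following property. Given $A\ge1$, let $\tau>0$ be small enough, and let $g:P\to\ell^\infty$ be continuous, with $\dist(g,K_0)\le\tau$ and $\dist(g,K)\le A\tau$ everywhere. Then there is a continuous $g':P\to\ell^\infty$ with $\|g'-g\|\le R\tau$ and $\dist(g',K_0)\le\tau/2$ everywhere.
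\end{lemma}
\begin{proof}
All the terms $o(\cdot)$ below refer to $\tau\to0$ and are uniform in $P$ and $g$. Triangulate $P$ so that $g$ oscillates by at most $\tau$ on each simplex. We define $g'$ on the $i$-skeleton so that
$$\|g'-g\|\le R_i\tau,\qquad\dist(g',K_0)=o(\tau),$$
with $R_i$ depending only on $\Lambda$ and $i$. On the vertices we take nearest points in $K_0$, and $R_0=1$.

Let $\sigma$ be an $(i+1)$-simplex. The set $g'(\partial\sigma)$ has diameter at most $(2R_i+1)\tau$ and lies in $B(z,(A+R_i+1)\tau)$ for some $z\in K$. By (G1), the space $(\tau^{-1}K_0,z)$ is $o(1)$-close to a $(\Lambda,k)$-connected space $Z$. Compose $g'|_{\partial\sigma}$ with a nearest-point map to $K_0$ and with a comparison map, and apply Lemma \ref{lem:transfer}. We get a continuous map $\partial\sigma\to Z$, which extends to $\sigma$ with image of diameter at most $\Lambda(2R_i+2)$.

Send this extension back to $K_0$ by the other comparison map, and keep the values of $g'$ on $\partial\sigma$. The resulting map has local oscillation $o(\tau)$. The relative version of Lemma \ref{lem:transfer}, with target $\ell^\infty$, makes it continuous with an error $o(\tau)$. This extends $g'$ to $\sigma$, with $R_{i+1}=\Lambda(2R_i+2)+R_i+2$.
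\end{proof}

We now iterate, stopping wherever the surface gets relatively far from $K$.

\begin{lemma}\label{lem:cone}
Let $\tau$ be small enough, and let $g:P\to\ell^\infty$ be continuous with $\dist(g,K_0)\le\tau$. Then there is a continuous $\hat g:P\to\ell^\infty$ with $\|\hat g-g\|\le2R\tau$ and
\begin{equation}\label{eq:cone}
\dist(\hat g(a),K_0)\le\tfrac12\dist(\hat g(a),K)\qquad\text{for all }a\in P.
\end{equation}
\end{lemma}
\begin{proof}
Put $\tau_j:=2^{-j}\tau$ and $g_0:=g$. We construct continuous maps $g_j$, and write $u_j:=\dist(g_j,K_0)$ and $v_j:=\dist(g_j,K)$. At each point of $P$ at least one of the following will hold:
$$
(\mathrm A_j)\quad u_j\le\tau_j;\qquad\qquad(\mathrm B_j)\quad u_j\le v_j/2\ \text{ and }\ v_j>10R\tau_j.
$$

Given $g_j$, choose a compact polyhedral neighbourhood $P_j$ of $\{v_j\le8R\tau_j\}$ inside $\{v_j\le10R\tau_j\}$. On $P_j$ we have $(\mathrm A_j)$. So Lemma \ref{lem:halve}, with $A=10R$, gives a map $g'_j$ on $P_j$. Let $\chi:P\to[0,1]$ be continuous, equal to $1$ on $\{v_j\le6R\tau_j\}$ and to $0$ on $\{v_j\ge8R\tau_j\}$. Define
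$$g_{j+1}:=g_j+\chi\,(g_j'-g_j).$$
There are three cases.
\begin{itemize}
\item Where $(\mathrm B_j)$ holds, $g_{j+1}=g_j$, and $(\mathrm B_{j+1})$ holds.
\item Where $v_j\le6R\tau_j$, we have $g_{j+1}=g_j'$, and $(\mathrm A_{j+1})$ holds.
\item Where $(\mathrm A_j)$ holds and $v_j>6R\tau_j$, we have $v_{j+1}>5R\tau_j=10R\tau_{j+1}$ and $u_{j+1}\le2R\tau_j$. So $(\mathrm B_{j+1})$ holds.
\end{itemize}
Since $\|g_{j+1}-g_j\|\le R\tau_j$, the maps converge uniformly to some $\hat g$. If $(\mathrm B_j)$ holds at $a$ for some $j$, then $\hat g(a)=g_j(a)$. Otherwise $\hat g(a)\in K_0$. In both cases \eqref{eq:cone} holds.
\end{proof}

Condition \eqref{eq:cone} says that, wherever the surface leaves $K$, it passes near a definite amount of the measure of $X\setminus K$. This gives the measure estimate.

\begin{lemma}\label{lem:whitney}
Let $\hat g:P\to B(x,\rho)\subseteq\ell^\infty$ be continuous and satisfy \eqref{eq:cone}, where $x\in K$ and $\rho\le1$. Then there is a continuous $h:P\to\G$ such that
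\begin{gather}
d(h(a),f(z))\le C\|\hat g(a)-z\|\qquad\text{for all }a\in P,\ z\in K,\label{eq:close}\\
\Hm^s\big(h(P)\setminus f(K\cap\hat g(P))\big)\le C\mu(B(x,3\rho)\setminus K).\label{eq:small}
\end{gather}
The constant depends only on $\G$, on the Lipschitz constant of $f$, and on $K_0$.
\end{lemma}
\begin{proof}
For $w\in K_0\setminus K$ put $t_w:=\dist(w,K)$, and let $q_w$ be the image under $f$ of a nearest point of $K$. Choose a maximal set $W\subseteq K_0\setminus K$ for which the balls $B(w,t_w/10)$ are pairwise disjoint. Every $z\in K_0\setminus K$ is then within $2t_z/9$ of $W$.

Put $v:=\dist(\hat g,K)$ and $U:=\{v>0\}\subseteq P$. By \eqref{eq:cone}, for each $a\in U$ we can choose $w(a)\in W$ with
$$
\|\hat g(a)-w(a)\|\le v(a),\qquad v(a)/3\le t_{w(a)}\le2v(a).
$$
Take a locally finite triangulation of the open set $U$ such that $\diam\hat g(\sigma)\le\min_\sigma v$ for every simplex $\sigma$, and order its vertices. On the simplex with vertices $a_0<\dots<a_i$ define
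$$h:=\langle q_{w(a_0)},\dots,q_{w(a_i)}\rangle.$$
On $P\setminus U$ define $h:=f\circ\hat g$.

Writing $w_l:=w(a_l)$, we have
\begin{equation}\label{eq:neighbours}
\|w_l-w_0\|\le12\,t_{w_0},\qquad t_{w_l}\ge t_{w_0}/12.
\end{equation}
By Lemma \ref{lem:simplex}, the image of the simplex has diameter at most $Ct_{w_0}$ and measure at most $Ct_{w_0}^s$. On this simplex $v$ is comparable to $t_{w_0}$, and $v(a)\le\|\hat g(a)-z\|$ for $z\in K$. This gives \eqref{eq:close} on $U$, and it is clear on $P\setminus U$. The map $h$ is continuous on $U$ by construction, and at the other points by \eqref{eq:close}.

We have no bound on the number of simplices. However, the image of a simplex depends only on the tuple $(w_0,\dots,w_i)$. By \eqref{eq:neighbours}, the disjointness of the balls and the doubling property of $K_0$, each $w_0$ begins a bounded number of tuples. Summing over the points $w\in W$ that occur, we get
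$$
\Hm^s(h(U))\le C\sum_wt_w^s\le C\sum_w\mu(B(w,t_w/10))\le C\mu(B(x,3\rho)\setminus K).
$$
This proves \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
By Lemma \ref{lem:transfer} there are continuous maps $D\to\ell^\infty$ within $o(r_m)$ of $\phi_m$. Lemma \ref{lem:cone} turns them into maps $\hat g_m$ that satisfy \eqref{eq:cone} and are still within $o(r_m)$ of $\phi_m$. Their images lie in $B(x,C_Dr_m)$. Put $K_m:=K\cap\hat g_m(D)$, so that (b) holds.

Let $h$ be the map that Lemma \ref{lem:whitney} associates with $\hat g_m$, and put $h_m:=\delta_{1/r_m}(f(x)^{-1}h)$. Taking $z=\phi_m(a)$ in \eqref{eq:close} gives (a). By \eqref{eq:small}, the measure in (c) is at most $Cr_m^{-s}\mu(B(x,3C_Dr_m)\setminus K)$. This tends to zero because $x$ is a density point of $K$.
\end{proof}

\section{Main results}\label{sec:main}

We keep the notation $s=Q-1$. We call a Borel set $A\subseteq\G$ \emph{invisible} if $\Hm^s(A\cap\partial^*\Omega)=0$ for every set $\Omega$ of finite perimeter. Left translations and dilations preserve this property. The next lemma says that invisible sets do not obstruct paths, even after sets of small measure are added to them.

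\begin{lemma}\label{lem:avoid}
Let $\Sigma_m\subseteq\G$ be compact sets of finite $\Hm^s$-measure. Suppose that $\Hm^s(\Sigma_m\setminus A_m)\to0$ for some invisible sets $A_m$. Let $\gamma:[0,1]\to\G$ be continuous and let $\eta>0$. Then, for large $m$, there is a continuous path $\gamma_m:[0,1]\to\G\setminus\Sigma_m$ with $|\gamma_m-\gamma|<\eta$.
\end{lemma}
\begin{proof}
Let $B$ be an open metric ball contained in an open Euclidean ball $U$. Let $\Omega$ be any union of components of $U\setminus\Sigma_m$. Then $\partial\Omega\subseteq\Sigma_m\cup\partial U$. By Lemma \ref{lem:simplex} and (P1), $\Omega$ has finite perimeter. By (P2) and the invisibility of $A_m$,
$$\Per(\Omega,B)\le C\Hm^s(\partial^*\Omega\cap\Sigma_m)\le C\Hm^s(\Sigma_m\setminus A_m).$$
So (P3) gives numbers $\eps_m\to0$, independent of $\Omega$, with
$$\min\{|B\cap\Omega|,|B\setminus\Omega|\}\le\eps_m.$$

It follows that, for large $m$, a single component of $U\setminus\Sigma_m$ covers $B$ up to measure $\eps_m$. Otherwise each component would meet $B$ in measure at most $\eps_m$. Since $|\Sigma_m|=0$, some union of components would then fill between one third and two thirds of $B$.

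Now choose $0=t_0<\dots<t_N=1$ and balls as above with $\gamma([t_{i-1},t_i])\subseteq B_i\subseteq U_i$, where $U_i$ has Euclidean diameter less than $\eta$. Let $\Omega_i$ be the large component of $U_i\setminus\Sigma_m$. The set $B_i\cap B_{i+1}$ is open and non-empty, so $\Omega_i$ meets $\Omega_{i+1}$ for large $m$. The sets $\Omega_i$ are path connected. Hence there is a path $\gamma_m$ with $\gamma_m([t_{i-1},t_i])\subseteq\Omega_i$ for every $i$.
\end{proof}

The following theorem does not depend on Theorem \ref{thm:DG}.

\begin{theorem}\label{thm:boundaries}
Let $X$ be a $(Q-1,n-1)$-space and let $f:X\to\G$ be Lipschitz. Then there are sets $\Omega_i$ of finite perimeter such that
$$\Hm^{Q-1}\Big(f(X)\setminus\bigcup_{i\in\mathbb N}\partial^*\Omega_i\Big)=0.$$
\end{theorem}
\begin{proof}
After removing a null set we may assume that $X$ is $\sigma$-compact. Then $f(X)$ is a Borel set of finite measure. Choose a countable family $\{\Omega_i\}$ that maximizes the measure of $f(X)\cap\bigcup_i\partial^*\Omega_i$. By maximality, the remainder $A:=f(X)\setminus\bigcup_i\partial^*\Omega_i$ is invisible. Suppose that $\Hm^s(A)>0$.

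By Lemma \ref{lem:good}, the set $f^{-1}(A)$ contains a good set $K$ of positive measure. Let $F:Y\to\G$ be a blow-up at a typical point of $K$. By Lemmas \ref{lem:blowup} and \ref{lem:top}, there are a domain $D\subseteq Y$ and a segment $\gamma$ with $I(F|_D,\gamma)\ne0$.

Let $h_m:D\to\G$ be given by Proposition \ref{prop:filling}. The sets $A_m:=f_m(K)$ are invisible and have finite measure. So Lemma \ref{lem:avoid} applies to $\Sigma_m:=h_m(D)$. We obtain maps arbitrarily close to $F|_D$ and to $\gamma$ whose images are disjoint. This contradicts $I(F|_D,\gamma)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Theorems \ref{thm:boundaries} and \ref{thm:DG} show that (ii) implies (i). A $\CH$-hypersurface is a countable union of compact sets, which are $(Q-1,n-1)$-spaces by Remark \ref{rem:examples}. So (i) implies (ii). For a Borel set of finite measure, the same remark shows that (i) implies (iii). Taking the inclusion map shows that (iii) implies (ii).

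Finally, let $E$ be $\CH$-rectifiable and let $f:E\to\G$ be Lipschitz. Extend $f$ to $\overline E$. Up to a null set, $E$ is covered by countably many compact subsets of $\overline E$ that lie in $\CH$-hypersurfaces. So $f(E)$ satisfies (ii).
\end{proof}

\begin{remark}
The last argument applies without change to a Lipschitz map from a $\CH$-rectifiable subset of one Carnot group to another Carnot group with the same $n$ and $Q$.
\end{remark}

\begin{remark}\label{rem:higher}
If $X$ is a $(Q-1,k)$-space with $k\ge n$, then every Lipschitz image of $X$ in $\G$ is $\Hm^{Q-1}$-null. Otherwise Lemmas \ref{lem:good} and \ref{lem:blowup} would give a blow-up that contradicts Lemma \ref{lem:top}.
\end{remark}

\section{Bi-Lipschitz pieces and Pauls' rectifiability}\label{sec:pieces}

\subsection{Injectivity of the blow-ups}
Once the image is known to lie in a hypersurface, the blow-ups are maps between manifolds of the same dimension. Proposition \ref{prop:filling} then lets us pass from their degree to the measure of the image of $f$.

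\begin{proposition}\label{prop:injective}
Let $X$ and $f$ be as in Theorem \ref{thm:B}. Let $K$ be a good set such that $f(K)$ lies in a $\CH$-hypersurface $S$. Then every blow-up $F$ at a typical point $x\in K$ is injective.
\end{proposition}
\begin{proof}
By (H1), $F$ takes values in $T:=T^{\rm I}_{f(x)}S$. Let $V$ be the horizontal normal to $S$ at $f(x)$, and let $\pi:\G\to T$ be as in (H2). Near $f(x)$, a defining function of $S$ is strictly monotone along the lines $t\mapsto p\exp(tV)$. So each of these lines meets a small neighbourhood of $f(x)$ in $S$ at most once. Left translations and dilations permute the lines, and $f$ is injective on $K$. Hence there is $r_0>0$ such that all the maps $\pi\circ f_m$ are injective on $K\cap B(x,r_0)$.

We claim that there are no disjoint domains $D,D'\subseteq Y$ and no point $w\in T$ with
\begin{equation}\label{eq:two}
\deg(F,D,w)\ne0\qquad\text{and}\qquad\deg(F,D',w)\ne0.
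\end{equation}
Suppose that there are. Apply Proposition \ref{prop:filling} to both domains, obtaining $h_m,K_m$ and $h_m',K_m'$. By (a), the maps $\pi\circ h_m$ and $\pi\circ h'_m$ converge uniformly to $F$. By \eqref{eq:two}, their images contain a fixed neighbourhood $O$ of $w$ in $T$ for large $m$. By (c) and (H2), each of $\pi(f_m(K_m))$ and $\pi(f_m(K_m'))$ covers $O$ up to a set whose measure tends to zero. So these two sets meet. But by (b), $K_m$ and $K'_m$ are disjoint subsets of $K\cap B(x,r_0)$ for large $m$. This contradicts the injectivity of $\pi\circ f_m$ and proves the claim.

The map $F:Y\to T$ is proper and has finite fibers. So each $a\in Y$ has a local degree $\iota(a)$, and the sum of $\iota$ over a fiber is a constant $\deg F$. By the claim, each fiber has at most one point with $\iota\ne0$. By Lemma \ref{lem:top}, such points are dense in $Y$. Therefore $\deg F\ne0$, and each fiber has exactly one such point.

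If $F$ is not injective, there are then $a\ne b$ with $F(a)=F(b)$ and $\iota(a)\ne0$. Take a small domain $D$ around $a$ that does not contain $b$. Then $\deg(F,D,w)=\iota(a)$ for all $w$ near $F(a)$. Choose $b'$ close to $b$ with $\iota(b')\ne0$, and a small domain $D'$ around $b'$. Now \eqref{eq:two} holds with $w=F(b')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take a maximal disjoint family of compact sets of positive measure on each of which $f$ is a bi-Lipschitz embedding into a $\CH$-hypersurface. The family is countable. Let $N$ be the complement of its union, and suppose that $\Hm^s(f(N))>0$. By Theorem \ref{thm:A} and Lemma \ref{lem:good}, $N$ contains a good set $K$ of positive measure whose image lies in a $\CH$-hypersurface.

At each typical point $x\in K$ we have
$$
\liminf_{z\to x,\ z\in K}\frac{d(f(z),f(x))}{d(z,x)}>0.
$$
Indeed, suppose that the ratio tends to zero along $z_m\to x$. A blow-up along $r_m:=d(z_m,x)$ then identifies two points at distance $1$, against Proposition \ref{prop:injective}.

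Since $f$ is injective on the compact set $K$, almost all of $K$ is therefore covered by the compact sets
$$\{x\in K:\ d(f(z),f(x))\ge d(z,x)/j\ \text{ for all }z\in K\},\qquad j\in\mathbb N.$$
One of them has positive measure, and $f$ is bi-Lipschitz on it. This contradicts maximality.
\end{proof}

\subsection{Consequences for homogeneous groups}
Let $\mathbb W$ be a homogeneous group with a homogeneous distance of Hausdorff dimension $Q-1$. As in \cite{Pau,CP}, a set $E\subseteq\G$ is \emph{$\mathbb W$-rectifiable} if countably many Lipschitz images of subsets of $\mathbb W$ cover it up to an $\Hm^{Q-1}$-null set. Since $\G$ is complete, these subsets can be taken to be compact.

\begin{corollary}\label{cor:Pauls}
Suppose that $\mathbb W$ has topological dimension $n-1$, and let $E\subseteq\G$ be $\mathbb W$-rectifiable. Then $E$ is $\CH$-rectifiable, and it is almost covered by countably many bi-Lipschitz images of subsets of $\mathbb W$. If $E$ lies in a $\CH$-hypersurface $S$, then $T^{\rm I}_pS$ is bi-Lipschitz equivalent to $\mathbb W$ for almost every $p\in E$.
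\end{corollary}
\begin{proof}
The first two assertions follow from Theorems \ref{thm:A} and \ref{thm:B}. For the third, let $f$ be a bi-Lipschitz map from a compact set $K\subseteq\mathbb W$ into $S$. Almost every $x\in K$ is a density point of $K$ such that $f(x)$ is a density point of $f(K)$ in $S$. By \eqref{eq:porous} and (H1), a blow-up at $x$ is a bi-Lipschitz map from $\mathbb W$ onto $T^{\rm I}_{f(x)}S$.
\end{proof}

\begin{remark}
Let $S$ be the smooth hypersurface of \cite[Section 5]{AL}, for which $n=8$ and $Q=13$. Each of its subsets of positive measure contains two points whose tangent groups are not bi-Lipschitz equivalent. It is left open there whether $S$ is rectifiable in the sense of Cole and Pauls. By Corollary \ref{cor:Pauls} and Remark \ref{rem:higher}, every Lipschitz map into $S$ from a subset of a homogeneous group of Hausdorff dimension $12$ and topological dimension at least $7$ has null image. Our argument does not cover groups of smaller topological dimension.
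\end{remark}

\begin{corollary}\label{cor:Holder}
Let $\G$ be non-commutative.
\begin{enumerate}[\rm(i)]
\item If $A\subseteq\R^{n-1}$ and $f:A\to\G$ is H\"older of exponent $\frac{n-1}{Q-1}$, then $\Hm^{Q-1}(f(A))=0$.
\item If $A\subseteq\R^{n}$ and $f:A\to\G$ is H\"older of exponent $\frac nQ$, then $\Hm^{Q}(f(A))=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), the map $f$ is Lipschitz on a subset of $\mathbb W:=(\R^{n-1},|\cdot|^{(n-1)/(Q-1)})$. If its image had positive measure, Corollary \ref{cor:Pauls} would make $\mathbb W$ bi-Lipschitz equivalent to a vertical hyperplane. But a vertical hyperplane contains a horizontal line, while $\mathbb W$ has no non-constant rectifiable curve because $n<Q$.

For (ii), apply (i) to the map $(f,0)$ with values in $\G\times\R$.
\end{proof}

For $\G=\mathbb H^1$ the exponent in (ii) is $3/4$. This is the case asked about in \cite[Section 3]{AL}.

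\subsection{Sharpness}\label{sub:sharp}

\begin{remark}[The topological dimension]
The space $([0,1],|\cdot|^{1/2})$ has a bi-Lipschitz embedding into $\R^3$ \cite{Ass}. Its product with $[0,1]$ is thus a $(3,2)$-space of positive measure that embeds into $\G=\R^4$. The image is not a $(3,3)$-space, so it is not rectifiable. Hence $n-1$ cannot be replaced by $n-2$ in Theorem \ref{thm:A}.
\end{remark}

\begin{remark}[The size of the class]
The $8$-dimensional group of \cite[Section 4]{AL} has uncountably many vertical hyperplanes that are pairwise non-isomorphic Carnot groups. By \cite{Pan}, no two of them are bi-Lipschitz equivalent. Suppose that a $(12,7)$-space has a Lipschitz image of positive measure in one of them. By Theorem \ref{thm:B}, its approximate tangents are bi-Lipschitz equivalent to that hyperplane on a set of positive measure. For a given space this can happen for only countably many of the hyperplanes. So no fixed countable family of $(12,7)$-spaces suffices in Theorem \ref{thm:A}.
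\end{remark}

\begin{remark}[The codimension]
The following example is of the type constructed in \cite{JNGV21}. Let $\varphi:\R\to\R$ be $\frac12$-H\"older, with oscillation at least $c|J|^{1/2}$ on every interval $J$. In $\mathbb H^1\times\R$, the map
$$((0,y,t),0)\mapsto((0,y,t),\varphi(t))$$
is a bi-Lipschitz embedding of a vertical subgroup of codimension two. Its image is Ahlfors regular. Every blow-up of the image is the graph of a function with the same two properties as $\varphi$, so it is not a vertical subgroup. Hence the image meets every $\CH$-submanifold of codimension two in a null set. This example does not settle the case of higher codimension in the Heisenberg groups themselves, which we do not treat.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Amb} L. Ambrosio, \emph{Some fine properties of sets of finite perimeter in Ahlfors regular metric measure spaces}, Adv. Math. 159 (2001).
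\bibitem{AK} L. Ambrosio, B. Kirchheim, \emph{Rectifiable sets in metric and Banach spaces}, Math. Ann. 318 (2000).
\bibitem{AMP} L. Ambrosio, M. Miranda Jr., D. Pallara, \emph{Special functions of bounded variation in doubling metric measure spaces}, Quad. Mat. 14 (2004).
\bibitem{AL} G. Antonelli, E. Le Donne, \emph{Pauls rectifiable and purely Pauls unrectifiable smooth hypersurfaces}, Nonlinear Anal. 200 (2020).
\bibitem{Ass} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983).
\bibitem{Bat} D. Bate, \emph{Characterising rectifiable metric spaces using tangent spaces}, Invent. Math. 230 (2022).
\bibitem{BK} M. Bonk, B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002).
\bibitem{CP} D. R. Cole, S. D. Pauls, \emph{$C^1$ hypersurfaces of the Heisenberg group are $N$-rectifiable}, Houston J. Math. 32 (2006).
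\bibitem{DS} G. David, S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.
\bibitem{Dav} G. C. David, \emph{Bi-Lipschitz pieces between manifolds}, Rev. Mat. Iberoam. 32 (2016).
\bibitem{DFO} D. Di Donato, K. F\"assler, T. Orponen, \emph{Metric rectifiability of $\mathbb H$-regular surfaces with H\"older continuous horizontal normal}, Int. Math. Res. Not. (2022).
\bibitem{FOR} K. F\"assler, T. Orponen, S. Rigot, \emph{Semmes surfaces and intrinsic Lipschitz graphs in the Heisenberg group}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{FM} H. Federer, A. P. Morse, \emph{Some properties of measurable functions}, Bull. Amer. Math. Soc. 49 (1943).
\bibitem{FS} B. Franchi, R. Serapioni, \emph{Intrinsic Lipschitz graphs within Carnot groups}, J. Geom. Anal. 26 (2016).
\bibitem{FSSC01} B. Franchi, R. Serapioni, F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. 321 (2001).
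\bibitem{FSSC03} B. Franchi, R. Serapioni, F. Serra Cassano, \emph{On the structure of finite perimeter sets in step 2 Carnot groups}, J. Geom. Anal. 13 (2003).
\bibitem{GN} N. Garofalo, D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{JNGV21} A. Julia, S. Nicolussi Golo, D. Vittone, \emph{Nowhere differentiable intrinsic Lipschitz graphs}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem{JNGV23} A. Julia, S. Nicolussi Golo, D. Vittone, \emph{Lipschitz functions on submanifolds of Heisenberg groups}, Int. Math. Res. Not. (2023).
\bibitem{LD} E. Le Donne, \emph{Metric spaces with unique tangents}, Ann. Acad. Sci. Fenn. Math. 36 (2011).
\bibitem{Mer} A. Merlo, \emph{Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups}, Anal. PDE 16 (2023).
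\bibitem{Orp} T. Orponen, \emph{Rickman rugs and intrinsic bilipschitz graphs}, arXiv:2011.08168.
\bibitem{Pan} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).
\bibitem{Pau} S. D. Pauls, \emph{A notion of rectifiability modeled on Carnot groups}, Indiana Univ. Math. J. 53 (2004).
\bibitem{Pre} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987).
\bibitem{Sem} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).
\bibitem{Ver} S. Verzellesi, \emph{Blow-ups and rectifiability of sets of finite perimeter in Carnot groups}, arXiv:2612.39469.
\end{thebibliography}

\end{document}
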